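# Simulating Arbitrary Pauli Hamiltonians with Local Time Steps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe a quantum circuit that simulates any time-independent Hamiltonian $H=\sum_j a_jP_j$, given as a sum of $L$ Pauli strings of weight at most $w$ with $a_1\ge\dots\ge a_L>0$. For evolution time $T$ it has $\widetilde O(w(L+T\max_j j^{3/2}a_j))$ gates. It works for every input state, depends polylogarithmically on the precision, and uses no quantum random-access memory. The standard bound is $\widetilde O(wL(1+\lambda T))$, where $\lambda=\sum_j a_j$. Our result replaces $\lambda$ in that bound by the 2-norm of the coefficients, and hence by $\|H\|$. It also gives every such Hamiltonian a block encoding with nearly linear size and normalization $O(\|H\|)$. The construction adapts the local time steps of tent-pitched space-time meshes.

## 1. Introduction

The input to a quantum simulation is usually a list of interaction terms. General-purpose algorithms cut the time interval into equal steps and go through the whole list in each step. The step length is about $1/\lambda$, where $\lambda$ is the sum of the strengths of the terms. This seems wasteful for two reasons. The sum $\lambda$ can exceed every energy of the system by a polynomial factor, and the weakest terms are read as often as the strongest. It is natural to ask whether one reading of the list can always advance the system by time $1/\|H\|$, and whether weak terms can be read less often still.

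Mesh generation has faced a similar difficulty. Erickson, Guoy, Sullivan, and Üngör [12] dispense with a global time step by giving each mesh vertex its own clock. They advance the earliest clocks by *tents* whose heights depend on the local geometry. A tent of the greatest admissible height can obstruct later tents, so they impose a stricter *progress constraint*. The total cost is then a sum of local rates.

We answer both questions affirmatively, using local time steps for the second. The $j$th strongest term receives a time step proportional to $j$. As in meshing, steps that are admissible one at a time are too long when used together, and a slightly stricter constraint restores progress. We borrow the idea of local time steps and some terminology from [12], but none of its geometric lemmas.

Section 2 states the problem and reviews earlier work. Section 3 sets up the clocks. Section 4 treats one tent, and Section 5 combines tents of different heights. Section 6 turns the resulting procedure into a circuit and proves the main theorem. Section 7 gives consequences, and Section 8 lists open questions.

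## 2. The Simulation Problem

We are given a Hamiltonian
$$H=\sum_{j=1}^L a_jP_j,\qquad a_1\ge a_2\ge\dots\ge a_L>0,$$
on $n$ qubits. Each $P_j$ is, up to sign, a tensor product of Pauli matrices with at most $w\ge1$ non-identity factors. No two of these strings agree up to sign. We ignore qubits that no term touches, so $n\le wL$. Define
$$\lambda=\sum_j a_j,\qquad \mu=\Big(\sum_j a_j^2\Big)^{1/2},\qquad \nu=\max_j\, j^{3/2}a_j .$$
Because $\mu^2=2^{-n}\operatorname{tr}H^2$, $ja_j^2\le\mu^2$, and $ja_j\le\lambda$, we have
$$\mu\le\|H\|\le\lambda\le\sqrt L\,\mu,\qquad \nu\le\min\{L\mu,\ \sqrt L\,\lambda\}.\tag{1}$$

A *circuit* is a fixed sequence of one- and two-qubit unitary gates, which may act on any qubits. A circuit $C$ *simulates* $H$ for time $T>0$ with error $\varepsilon<1/2$ if
$$\big\|\,C|0\rangle|\psi\rangle-|0\rangle e^{-iHT}|\psi\rangle\big\|\le\varepsilon$$
for every unit vector $\psi$, where $|0\rangle$ is the state of the ancillas. We count every gate, including those that load the description of $H$. The notation $\widetilde O$ hides a fixed polynomial in $\log(wL(2+\lambda T)/\varepsilon)$.

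### Previous Results

Truncated Taylor series [5] and qubitization [21] use $\widetilde O(wL(1+\lambda T))$ gates. In terms of the spectral norm, this guarantees only $\widetilde O(wL^{3/2}\|H\|)$ gates per unit time. Low's sparse-matrix algorithm [20] gives the same power of $L$ once its oracles are built from gates. Much effort has gone into reducing $\lambda$ for particular systems; see, for example, [19]. Specialized table lookups need only about $\sqrt L$ non-Clifford gates [6, 22], but their total size is still linear in $L$. Lookups made in parallel can share their cost [2, 18], but the lookups in qubitization are sequential.

Product formulas exploit commutativity [10]. For constant $w$, they use about $Lg$ gates per unit time, where $g$ is the largest total strength at one qubit. Murota, Dai, and Koczor [23] recently obtained product formulas with polylogarithmic overhead. On lattices with uniform strengths, nearly optimal circuits are due to Haah, Hastings, Kothari, and Low [15], with a recent improvement by Shen et al. [25]. These methods remain better than ours for sparse interactions of uniform strength. Bounds in terms of 2-norms are known for product formulas when the input state or the Hamiltonian is random [9].

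Campbell's randomized compiler [8] avoids the factor $L$ but uses $O((\lambda T)^2/\varepsilon)$ rotations. It can be combined with a product formula for the strong terms [17]. Wan, Berta, and Campbell [26], and Granet and Dreyer [14], express $e^{-iHT}$ exactly as a multiple of the average of a random circuit, and use this to estimate spectra and observables. Their circuits also have length quadratic in $\lambda T$.

Different time steps for terms of different strengths appear in [16] and [15, Appendix B.1]. Low [20] nests many time scales, paying a multiplicative overhead at each one.

Gate lower bounds that grow with $T$ are proved in [15] by letting the Hamiltonian vary in time; see [27] for more recent lower bounds. For a time-independent Hamiltonian, counting arguments cannot go beyond $\widetilde O(wL)$, since that many bits describe the evolution to the required accuracy.

### New Results

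Theorem 6 gives a simulation circuit with $\widetilde O(w(L+\nu T))$ gates. By (1), this is at most each of
$$\widetilde O\big(wL(1+\mu T)\big),\qquad \widetilde O\big(wL(1+\|H\|T)\big),\qquad \widetilde O\big(w(L+\sqrt L\,\lambda T)\big).\tag{2}$$
To our knowledge, none of these bounds was known for arbitrary Pauli sums and worst-case inputs. Local time steps make the bound in terms of $\nu$ polynomially smaller than all three when the strengths vary widely.

Several of our tools are known. Lemma 1 is a discrete form of the Poisson identity of Granet and Dreyer [14]. Lemma 2 is a variant of oblivious amplitude amplification [4], and repairing only the failed segments of a simulation goes back to Cleve et al. [11]. Our data movement uses ideas from oblivious Turing machines [24], universal circuits [3], and lookup by sorting [2]. What is new is their combination: we run a long random circuit in superposition for the price of one reading of the input, and we nest such runs without multiplying their overheads.

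## 3. A Front of Clocks

Let $h=\lfloor\log_2L\rfloor$, and pad the list with zero terms to length $2^{h+1}-1$. For $0\le\ell\le h$, *level* $\ell$ consists of the $2^\ell$ terms with $2^\ell\le j<2^{\ell+1}$. Let $H_\ell$ be their sum. The coefficients in level $\ell$ satisfy
$$0\le a_j\le\nu\,2^{-3\ell/2}.\tag{3}$$

We divide time into *slots* of a length $\tau$ to be chosen later. A *window* of level $\ell$ is a dyadic interval of $2^\ell$ slots, and a *tent* is a level together with one of its windows. We intend to spend $\widetilde O(w2^\ell)$ gates on such a tent. That is enough to read its level, and it amounts to $\widetilde O(w)$ gates per slot.

The clock of a level shows the end of its latest window. The front advances by moving an earliest clock across its next window, with ties going to the highest level. Thus the tents are started in the order of a binary recursion. Unlike a tent in a mesh, ours is finished only after the smaller tents within its window, and it may have to be repeated.

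We call a window of level $h$ an *epoch*. To specify the operator applied in an epoch, divide every slot into $D=2^b$ *instants*, and set
$$U=\big(e^{-i\tau H_h/D}\cdots e^{-i\tau H_0/D}\big)^{2^hD}.$$
The product in parentheses differs from $e^{-i\tau H/D}$ by at most $(\lambda\tau/D)^2$. Hence, if $T$ consists of $N$ epochs,
$$\|U^N-e^{-iHT}\|\le(\lambda T)^2/D.\tag{4}$$
Instants serve only as $b$-bit time stamps, so our cost will be polynomial in $b$.

## 4. Pitching a Single Tent

Suppose that $\nu\tau\le1$. For each term $j$ in level $\ell$, inequality (3) lets us define $\varphi_j\in[0,\pi/2]$ and a rotation $R_j$ by
$$\sin\varphi_j=2^\ell\tau a_j,\qquad R_j=e^{-i\varphi_jP_j}.$$
A *kick* is a pair $(j,u)$, meaning that $R_j$ is applied at instant $u$. A random *sample* for a tent is drawn independently in each slot of its window. In each slot, we draw a Poisson number of kicks with mean 1. Every kick has an independent uniform index in the level and an independent uniform instant in the slot.

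Fix a window of level $\ell$ and a collection $\Sigma$ of kicks from higher levels that lie in it. We define a unitary $V_\ell(\Sigma)$ by going through the instants of the window in order. At each instant, apply $e^{-i\tau H_0/D},\dots,e^{-i\tau H_\ell/D}$, followed by the kicks of $\Sigma$ at that instant. Simultaneous kicks are ordered by increasing level, and within a level in the order drawn. In particular, $V_h(\varnothing)=U$.

For a sample $\sigma$ of level $\ell$, define $Y_\ell(\Sigma,\sigma)$ in the same way, but replace each factor $e^{-i\tau H_\ell/D}$ by the kicks of $\sigma$ at that instant.

**Lemma 1.** *Let $\kappa_\ell=\sum_j(1-\cos\varphi_j)$, summed over level $\ell$. Then $\kappa_\ell\le(\nu\tau)^2$, and for every $\Sigma$,*
$$\mathbb E_\sigma\,Y_\ell(\Sigma,\sigma)=e^{-\kappa_\ell}\,V_\ell(\Sigma).$$

**Proof.** Since $P_j^2=I$, the average rotation of level $\ell$ is
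$$\bar R=2^{-\ell}\sum_j(\cos\varphi_j\,I-i\sin\varphi_j\,P_j)=(1-2^{-\ell}\kappa_\ell)I-i\tau H_\ell .$$
By the splitting property of the Poisson distribution, the numbers of kicks at different instants are independent Poisson variables with mean $1/D$. The indices are independent as well. The product of the kicks at one instant therefore has expectation
$$\sum_{k\ge0}\frac{e^{-1/D}}{k!\,D^k}\,\bar R^{\,k}=e^{(\bar R-I)/D}=e^{-\kappa_\ell/(2^\ell D)}\,e^{-i\tau H_\ell/D}.$$
The operator $Y_\ell$ is linear in each of these $2^\ell D$ independent products, which proves the identity. Finally, (3) gives $1-\cos\varphi_j\le\sin^2\varphi_j\le(\nu\tau)^22^{-\ell}$, and the level has $2^\ell$ terms. ∎

If we prepare the sample in superposition, apply $Y_\ell$, and undo the preparation, we obtain $V_\ell$ with amplitude $e^{-\kappa_\ell}$. We call this a *pass*. For one tent in isolation, the *amplitude constraint*
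$$\boxed{\nu\tau\le1}$$
is sufficient, since amplitude amplification then needs only a constant number of passes.

However, each pass repeats all the smaller tents in the window. Even three passes per tent would multiply the work at level 0 by about $3^h=\Theta(L^{\log_23})$. We therefore put
$$m=3(h+1),\qquad \theta=\frac{\pi}{4m},$$
and from now on impose the *progress constraint*
$$\boxed{\nu\tau\le\theta/2.}\tag{5}$$
Under this constraint a single pass usually succeeds, and we amplify only when it fails.

Give each level a *sample register*, whose basis states encode samples. Several basis states may encode the same sample, and until Section 6 the register may be infinite-dimensional. Let $A$ be a unitary such that measuring $A|0\rangle$ gives a random sample. We regard $Y_\ell$ and $V_\ell$ as unitaries controlled by the sample registers.

By (5), $\cos\theta\le e^{-\theta^2/2}\le e^{-\kappa_\ell}$. So we can give each level one more qubit and a rotation $G$ of that qubit with $\langle0|G|0\rangle=e^{\kappa_\ell}\cos\theta$. A forward pass is the unitary
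$$W=G\,A^\dagger\,Y_\ell\,A,$$
and a backward pass is $W^\dagger=G^\dagger A^\dagger Y_\ell^\dagger A$. Let $\Pi$ project both registers of level $\ell$ onto $|0\rangle$, and let $Z=2\Pi-I$. Lemma 1 says that
$$\Pi W\Pi=\cos\theta\;|0\rangle\langle0|\otimes V_\ell.\tag{6}$$

**Lemma 2.** *For every joint state $\psi$ of the system and the registers of higher levels,*
$$\Pi W|0,\psi\rangle=\cos\theta\,|0,V_\ell\psi\rangle,\qquad (ZWZW^\dagger)^m(I-\Pi)W|0,\psi\rangle=\sin\theta\,|0,V_\ell\psi\rangle .$$
*The same holds with $W$ and $W^\dagger$ exchanged and $V_\ell$ replaced by $V_\ell^\dagger$.*

**Proof.** The first identity is (6). Since $V_\ell$ is unitary, (6) and its adjoint give unit vectors $\xi,\zeta$ in the kernel of $\Pi$ with
$$W|0,\psi\rangle=\cos\theta\,|0,V_\ell\psi\rangle+\sin\theta\,\zeta,\qquad W^\dagger|0,V_\ell\psi\rangle=\cos\theta\,|0,\psi\rangle-\sin\theta\,\xi .$$
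Applying $W$ to the second equation yields $W\xi=-\sin\theta\,|0,V_\ell\psi\rangle+\cos\theta\,\zeta$.

Thus $W$ maps the plane with orthonormal basis $(|0,\psi\rangle,\xi)$ to the plane with orthonormal basis $(|0,V_\ell\psi\rangle,\zeta)$, and its matrix is the rotation by $\theta$. In both planes, $Z$ has matrix $\operatorname{diag}(1,-1)$. Hence $ZWZW^\dagger$ rotates the second plane by $-2\theta$. Because $2m\theta=\pi/2$, its $m$th power takes $\zeta$ to $|0,V_\ell\psi\rangle$.

The last claim follows by starting from the adjoint of (6). ∎

A failure has probability less than $\theta^2$ and costs $2m=O(1/\theta)$ further passes. The expected number of passes is therefore $1+O(\theta)$, a factor we can afford at all $h+1$ levels.

## 5. Tents of All Heights

For $\ell\ge1$, let $\Sigma'$ and $\Sigma''$ be the kicks of $\Sigma\cup\sigma$ in the first and second halves of the window. The definitions give
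$$Y_\ell(\Sigma,\sigma)=V_{\ell-1}(\Sigma'')\,V_{\ell-1}(\Sigma').\tag{7}$$
The operator $Y_0$ is just a product of kicks. This leads to the following procedure for applying $V_\ell$.

> **Pitch$(\ell)$.** Perform the pass $W$ and measure $\Pi$. If the outcome is $\Pi$ (*success*), stop. Otherwise (*failure*), perform $W^\dagger,Z,W,Z$ in this order, $m$ times.

To apply $V_\ell^\dagger$, we exchange $W$ and $W^\dagger$. Within a pass of level $\ell\ge1$, we apply $Y_\ell$ or its inverse by two recursive calls, using (7). At level 0 we apply the kicks directly.

The *history* $\eta$ of a call is the sequence of all its measurement outcomes, including those of recursive calls. Let $c_\eta$ be the product of one factor $\cos\theta$ for each success and one factor $\sin\theta$ for each failure.

**Lemma 3.** *Suppose that the registers of levels $0,\dots,\ell$ are in state $|0\rangle$ when Pitch$(\ell)$ is called. The unnormalized branch with history $\eta$ returns them to $|0\rangle$ and applies $c_\eta V_\ell^{\pm1}$ to the remaining registers. In particular, $\eta$ has probability $c_\eta^2$ for every input.*

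**Proof.** We use induction on $\ell$. Fix the histories of the recursive calls. By the induction hypothesis and (7), each pass restores the lower registers and applies $W^{\pm1}$ multiplied by the scalars of its two calls. At level 0, it applies $W^{\pm1}$ itself. Lemma 2 now supplies the operator $V_\ell^{\pm1}$ and the remaining factor $\cos\theta$ or $\sin\theta$. ∎

Charge $2^k$ for each pass of level $k$. Let $X_\ell$ be the total *charge* of a call to Pitch$(\ell)$, including its recursive calls. Without failures we would have $X_h=(h+1)2^h$. The progress constraint keeps the charge near that value.

**Lemma 4.** *Let $0<\delta<1$, $B=e(h+1)2^h$, and $M=\lceil2mB(1+\ln(1/\delta))\rceil$. Then $\Pr[X_h>M]\le\delta$.*

**Proof.** Let $s=1/(2mB)$ and $y_\ell=(\ell+1)2^\ell(1+3/m)^{\ell+1}$. Since $3/m=1/(h+1)$, we have $y_\ell\le B$ for all $\ell\le h$. We prove by induction that $\mathbb E\,e^{sX_\ell}\le e^{sy_\ell}$, starting from $X_{-1}=y_{-1}=0$.

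Put $z=2^\ell+2y_{\ell-1}$. Then $(1+3/m)z\le y_\ell$, and so $2msz\le1$. The probabilities in Lemma 3 factor, so the histories of the recursive calls are independent of each other and of the outcome at level $\ell$. Each pass therefore contributes a factor of at most $e^{sz}$. There is one pass on success, and there are $2m+1$ on failure. Using $e^x-1\le2x$ for $0\le x\le1$, we obtain
$$\mathbb E\,e^{sX_\ell}\le e^{sz}\big(1+\sin^2\theta\,(e^{2msz}-1)\big)\le e^{sz}(1+4m\theta^2sz).$$
Since $4m\theta^2=\pi^2/(4m)<3/m$, this is at most $e^{(1+3/m)sz}\le e^{sy_\ell}$.

Markov's inequality now gives $\Pr[X_h>M]\le e^{sB-sM}\le\delta$. ∎

## 6. Building the Circuit

Three obstacles remain. Samples have unbounded length. The qubits on which a kick acts are specified in superposition. Finally, the order of the operations depends on measurement outcomes.

### Finite samples

Fix an integer $q$ such that $q+1$ is a power of 2. For each slot, the *truncated* sample register holds a counter $k\in\{0,\dots,q\}$ and $q$ pairs $(j,u)$, of which the first $k$ are the kicks. The unitary $A$ prepares each counter with amplitudes proportional to $1/\sqrt{k!}$ and applies Hadamard gates to the pairs. This produces a random sample conditioned on no slot having more than $q$ kicks.

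The excluded event has probability $p\le2^h/(q+1)!$. To compare with the exact procedure, add one basis state for each excluded sample, and let $A$ fix these new states. The exact distribution is represented by a state $\sqrt{1-p}\,A|0\rangle+\sqrt p\,\chi$, where $\chi$ is a unit vector supported on the new states. Following $A$ by a rotation in the plane of $A|0\rangle$ and $\chi$ gives an exact preparation $A^*$ with
$$\|A^*-A\|\le\beta,\qquad\text{where }\beta=\sqrt{2^{h+1}/(q+1)!}.\tag{8}$$
Both $b$ and $q$ will be logarithmic, so we absorb them into $\widetilde O$.

### Moving the data

We use a standard *batch lookup*. Given a table of at most $r$ entries with distinct keys, and at most $r$ query keys, it finds the value for every query or reports its absence. Sort the entries and queries together by key with Batcher's network [1], placing an entry before the queries with the same key. Copy the values forward in one sweep, and then undo the sort. For $v$-bit keys and values, this takes $O(rv\log^2(2r))$ gates. It is reversible if we keep the intermediate bits.

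**Lemma 5.** *With truncated samples, a pass of level $\ell$ and the measurement or reflection after it can be performed exactly by its recursive calls and at most seven other operations. These operations come from a set of $O(1)$ operations for that level, each of size $\widetilde O(w2^\ell)$.*

**Proof.** Store the system in an array of $n$ cells, each holding one qubit and a label that names it. A *record* of a kick contains its instant within the slot, its signed angle, and the labels and Pauli letters of its qubits. We assume here that the angles have $b$ binary digits; we arrange this in Theorem 6. A record then has $\widetilde O(w)$ bits. Unused records have angle zero and no qubits. Let
$$n_\ell=\min\{n,\ w2^\ell((h+1)q+2)\}.$$
Whenever Pitch$(\ell)$ is called, we maintain two invariants.

1. A list $S_\ell$ describes $\Sigma$, with $q$ records for each slot of the window and each higher level.
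2. The first $n_\ell$ cells contain every qubit touched by a kick of $\Sigma$ or by a term of level at most $\ell$.

Both hold at level $h$, where $\Sigma$ is empty and $n_h=n$.

Suppose $\ell\ge1$. Before recursing on either half of the window, we apply an operation *Enter*. It first builds $S_{\ell-1}$ from the corresponding halves of $S_\ell$ and of the level-$\ell$ sample. The new records come from one batch lookup in the table of level $\ell$, which is built into the circuit.

A second batch lookup marks those of the first $n_\ell$ cells whose labels occur in $S_{\ell-1}$ or in a term of level less than $\ell$. By invariant 2, all these qubits are present. They belong to at most $2^{\ell-1}hq$ records and fewer than $2^\ell$ terms, so there are at most $n_{\ell-1}$ of them. A sorting network of controlled swaps moves the marked cells to the front. This establishes both invariants for the recursive call, using $\widetilde O(w2^\ell)$ gates.

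After the call we apply *Leave*, the inverse of Enter. The bits computed by Enter depend only on the labels, on $S_\ell$, and on the level-$\ell$ sample. They do not depend on the system qubits. The recursive call restores the order of the labels and uses these other data only as controls. Therefore Leave restores the array and erases all the computed bits exactly. In particular, no copy of the level-$\ell$ sample remains when $A^\dagger$ is applied.

At level 0, one operation applies $Y_0^{\pm1}$. It writes the records of the level-0 sample and sorts all $(h+1)q$ records into the order of Section 4. For each record in turn, a batch lookup assigns a Pauli letter to each of the first $n_0$ cells. We can then apply the string $P$, controlled by an auxiliary qubit, with $O(n_0)$ gates. Conjugating a rotation $e^{-i\varphi X}$ of the auxiliary qubit by this controlled string gives $e^{-i\varphi X\otimes P}$. With the auxiliary qubit in state $|+\rangle$, this applies $e^{-i\varphi P}$. The rotation takes $O(b)$ gates controlled by the digits of the angle. For the inverse, we reverse the order and the signs. We then erase all intermediate data. The total size is $\widetilde O(w)$.

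The operations of a pass are thus $A$, two Enter–Leave pairs (or the level-0 operation), $G^{\pm1}A^\dagger$, and the measurement or $Z$. Those not discussed above plainly have size $\widetilde O(2^\ell)$. ∎

### A fixed schedule

An operation of level $\ell$ is expensive, but it can afford to wait for a time proportional to its cost. This lets us fix the schedule in advance.

**Theorem 6.** *For every Hamiltonian $H$ as in Section 2, every $T>0$, and every $0<\varepsilon<1/2$, there is a circuit that simulates $H$ for time $T$ with error $\varepsilon$, using $\widetilde O(w(L+\nu T))$ gates and $\widetilde O(wL)$ ancillas.*

**Proof.** Set
$$N=\Big\lceil\frac{2\nu T}{\theta\,2^h}\Big\rceil,\qquad \tau=\frac{T}{N2^h},\qquad \delta=\Big(\frac{\varepsilon}{12N}\Big)^2 .$$
Then (5) holds, and $N2^h=\widetilde O(L+\nu T)$. Take $M$ from Lemma 4, and choose $q=O(\log(M/\delta))$ so that $7M\beta\le\delta$.

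*Rounding.* Every angle $\varphi_j$ is less than 1. Round it down to $b$ binary digits, and redefine $a_j=\sin\varphi_j/(2^\ell\tau)$. No coefficient increases, so (3) and (4) still hold. The operator $HT$ changes by at most $(h+1)N2^{h-b}$ in norm. For a suitable $b=O(\log(L(2+\lambda T)/\varepsilon))$, the resulting $U^N$ is within $\varepsilon/2$ of the original $e^{-iHT}$. It remains to implement $U$ with error $6\sqrt\delta=\varepsilon/(2N)$ using $\widetilde O(w2^h)$ gates.

*The schedule.* The next operation of Pitch$(h)$ is determined by its recursion stack, which has $O((h+1)\log m)$ bits and can be updated with $\widetilde O(1)$ gates. Our circuit $C$ has rounds $t=1,\dots,7M$. In round $t$, it makes one *offer* to each level $\ell$ such that $2^\ell$ divides $t$.

An offer contains every operation of that level, each controlled on its being the operation the stack requests. A measurement is replaced by writing its outcome on a fresh qubit. The offer ends by writing the next stack in a fresh register; the stack is unchanged if no operation was performed. By Lemma 5, an offer has size $\widetilde O(w2^\ell)$. Level $\ell$ receives at most $7M/2^\ell$ offers, so $C$ has size $\widetilde O(wM)=\widetilde O(w2^h)$. The cell labels are written at the start and erased at the end by NOT gates.

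A requested operation of level $\ell$ is performed within $2^\ell$ rounds. Call a complete history *good* if its charge is at most $M$. Since each pass accounts for at most seven operations, every good history finishes within the $7M$ rounds. It leaves a basis state $|r_\eta\rangle$ in the stack and outcome registers. This state is independent of $H$ and is orthogonal to the states left by all other branches.

*The error.* Let $K_\eta$ be the map that the truncated procedure applies along history $\eta$. By Lemma 5,
$$C|0,\psi\rangle=\sum_{\eta\text{ good}}|r_\eta\rangle\,K_\eta|0,\psi\rangle+\rho,$$
where $\rho$ is orthogonal to the sum.

Now consider the truncated and exact procedures on the enlarged sample registers, with no data movement, so that Enter and Leave do nothing. Record their outcomes coherently and run each for $7M$ operations, idling after termination. By (8), corresponding steps differ by at most $\beta$ in operator norm. The final states therefore differ by at most $7M\beta\le\delta$, and so do their projections onto the good histories. By Lemma 3, the sum above is within $\delta$ of
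$$|\gamma\rangle|0,U\psi\rangle,\qquad\text{where }|\gamma\rangle=\sum_{\eta\text{ good}}c_\eta|r_\eta\rangle .$$
Lemma 4 gives $\|\gamma\|^2\ge1-\delta$. Hence $\|\rho\|^2\le1-(\sqrt{1-\delta}-\delta)^2\le3\delta$, and
$$\big\|\,C|0,\psi\rangle-|\gamma\rangle|0,U\psi\rangle\big\|\le3\sqrt\delta .$$

*Cleaning up.* The vector $\gamma$ depends on neither $\psi$ nor $H$. Let $C_0$ be the circuit built with the same parameters and registers, but with every coefficient equal to zero. The same estimate shows that $C_0|0,U\psi\rangle$ is within $3\sqrt\delta$ of $|\gamma\rangle|0,U\psi\rangle$. Therefore $C_0^\dagger C$ implements $U$, with its ancillas restored, to error $6\sqrt\delta$.

We repeat $C_0^\dagger C$ for the $N$ epochs, reusing the ancillas. The errors add to at most $\varepsilon/2$, and the total size is $\widetilde O(wN2^h)$. ∎

## 7. Consequences and Examples

The bounds (2) follow from Theorem 6 and (1). The circuit is built from the list of terms alone, without knowledge of $\|H\|$.

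Many quantum algorithms access $H$ through a *block encoding*: a circuit $C$ whose block $(\langle0|\otimes I)C(|0\rangle\otimes I)$ approximates $H/\alpha$. Their running times grow with the normalization $\alpha$, which for an exact encoding is at least $\|H\|$. The usual construction has size $\widetilde O(wL)$ and normalization $\lambda$. We can keep that size and make the normalization optimal up to a constant.

**Theorem 7.** *Given $H$, any number $\alpha\ge\|H\|$, and $0<\varepsilon<1/2$, there is a circuit with $wL\operatorname{polylog}(wL/\varepsilon)$ gates whose block is within $\varepsilon$ of $H/(\pi\alpha)$.*

**Proof.** Gilyén, Su, Low, and Wiebe [13, Corollary 71] prove the following. If $F$ is Hermitian and $\|F\|\le1/2$, then $O(\log(1/\varepsilon))$ controlled applications of $e^{\pm iF}$, and as many further gates, give a circuit whose block is within $\varepsilon/2$ of $2F/\pi$.

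Take $F=H/(2\alpha)$. We implement $e^{\pm iF}$ by applying Theorem 6 to $\mp H$, with $T=1/(2\alpha)$ and error a small constant times $\varepsilon/\log(1/\varepsilon)$. By (1), $\nu T\le L/2$ and $\lambda T\le\sqrt L/2$. Adding a control to each gate changes the size by a constant factor. ∎

This size is optimal up to polylogarithmic factors. Terms with disjoint supports already require $\Omega(wL)$ gates. Nearly $L$ gates are needed even if we fix any $L$ strings, set $a_j=1$, and vary only the signs. Indeed, a block encoding with normalization at most $\pi L$ and error $1/(8L)$ determines all $L$ signs through its traces against the strings. It still does so after each of its $r$ gates is rounded to precision $1/(8Lr)$. There are $2^{O(r\log(nLr))}$ rounded circuits, so some choice of signs requires $r=\Omega(L/\log(nL))$.

We close this section with three examples.

*Interacting fermions.* An arbitrary Hamiltonian with one- and two-body interactions on $n$ orbitals has $L=O(n^4)$, and $w=O(\log n)$ under the Bravyi–Kitaev encoding [7]. Theorem 6 gives $\widetilde O(n^4+n^2\lambda T)$ gates in total, with no assumption of sparsity or low rank. Qubitization of the same sum uses $\widetilde O(n^4+n^4\lambda T)$.

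*Dense spin systems.* Suppose that all $\Theta(n^4)$ strings of weight four occur, with coefficients of magnitude 1 and arbitrary signs. Per unit time, and up to subpolynomial factors, qubitization uses $n^8$ gates and the commutator bound for product formulas gives $n^7$. Theorem 6 gives $n^6$.

*Graded strengths.* If $a_j=j^{-3/2}$, then $\nu=1$, and the circuit has $\widetilde O(w(L+T))$ gates however the strings overlap. Each bound in (2) is at least $w\sqrt L\,T$ here. The saving comes from the local steps: the strongest term is read about once per unit time, and the weakest about once per $L$ units.

## 8. Further Research

We have shown that the 1-norm of the coefficients is not an inherent cost of simulating or block-encoding a Pauli sum. We have not shown that the term $\nu T$ is optimal for long times. A matching lower bound would exceed the description length of the input, so it would need an argument other than counting.

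Our circuits use $\widetilde O(wL)$ ancillas and several logarithmic factors, and we make no claim about practical instances. What is the best trade-off between gates and workspace?

Finally, the construction ignores commutation between terms, whereas product formulas and lattice algorithms rely on it. A front indexed by both position and strength might combine the two savings.
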